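# Near-linear visit counts for ×b-orbits of ×a-typical points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a,b\ge2$ be multiplicatively independent integers and let $\mu$ be a non-atomic $\times a$-invariant probability measure on the circle. Hochman recently proved that $\mu$-almost every point has a dense $\times b$-orbit. We prove that this orbit visits each open arc at least $n^{1-\varepsilon}$ times in its first $n$ steps, for every $\varepsilon>0$ and infinitely many $n$. No entropy assumption is made. The arc may also move with time, which answers a question of Hochman on translates. The result follows from a uniform theorem about individual real numbers. That theorem also shows that, for almost all $n$, any given word occurs at least $n^{1-\varepsilon}$ times in the base-$b$ expansion of $a^n$.

## 1. Introduction

Throughout, $a,b\ge 2$ are multiplicatively independent integers, so that $\alpha=\log a/\log b$ is irrational. We write $\mathbb T=\mathbb R/\mathbb Z$ and $T_ax=ax \bmod 1$. The distance from $x$ to the nearest integer is $\|x\|$.

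### 1.1 Known results

Let $\mu$ be an ergodic $T_a$-invariant probability measure. If $\mu$ has positive entropy, then $\mu$-almost every point is normal in base $b$. This is due to Host [11], Lindenstrauss [12] and Hochman–Shmerkin [10]. Without an entropy assumption, the best result I know is the following.

**Theorem** (Hochman [9, Theorem 1.2]). *If $\mu$ is non-atomic, then $\mu$-almost every point has a dense $T_b$-orbit.*

Density says that the number of visits to an arc tends to infinity, but gives no rate.

Two later papers are related. Becher, Bugeaud and Lew Deveali [2] construct numbers of zero entropy in base $a$ that are normal in every independent base. The non-zero base-$a$ digits of these numbers have density zero, so they form a null set for every non-atomic invariant measure. Schmieding [15] classifies $\times a,\times b$-invariant random compact sets of positive dimension. Neither paper gives a rate in Hochman's theorem.

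### 1.2 New results

We obtain a rate with the best possible exponent.

**Theorem 1.** *Let $\mu$ be a non-atomic $T_a$-invariant Borel probability measure on $\mathbb T$, and let $(\omega_j)_{j\ge0}$ be any sequence in $\mathbb T$. Put*
$$V_n(x,I)=\#\{0\le j<n:\ b^jx+\omega_j\in I\}.$$

1. *For $\mu$-almost every $x$ and every non-empty open arc $I$,*
$$\limsup_{n\to\infty}\frac{\log V_n(x,I)}{\log n}=1 .$$
2. *If $\mu$ gives no mass to the Liouville numbers, then also $\mu\{x:V_n(x,I)\ge n^{1-\varepsilon}\}\to1$ as $n\to\infty$, for every such $I$ and every $\varepsilon>0$.*

The case $\omega_j=0$ strengthens Hochman's theorem. For example, apply it to a Sturmian measure. This gives numbers of minimal complexity in base $a$ such that, in every independent base, every word occurs at least $n^{1-\varepsilon}$ times among the first $n$ digits, for infinitely many $n$.

Theorem 1 also answers [9, Problem 1.7] affirmatively. That problem asks whether an infinite minimal set $X$ of the map $x\mapsto a(x+t)-t$ must contain a point with dense $T_b$-orbit. The set $X+t$ is infinite and $T_a$-minimal, so it carries a non-atomic invariant measure. Apply Theorem 1 to this measure with $\omega_j=-b^jt$.

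We deduce Theorem 1 from a uniform statement in which no measure appears.

**Theorem 2.** *For all $\varepsilon,\rho\in(0,1)$ there are positive integers $Q,N_0$ with the following property. Let $N\ge N_0$ and $H>0$, and let $x$ be an irrational number with*
$$\|Q(ab)^Nx\|\ge b^{-H}.$$
*Let $I_0,I_1,\dots$ be any open arcs of length $\rho$. Then, for all but at most $\varepsilon N$ integers $u\in[0,N)$,*
$$\#\{0\le j<H+(\alpha+3)N:\ a^ub^jx\in I_j\}\ \ge\ N^{1-\varepsilon}.$$

It has two further consequences.

**Corollary 3.** *Let $w$ be a word in the digits $0,\dots,b-1$, and let $\varepsilon>0$. For all $n$ outside a set of density zero, $w$ occurs at least $n^{1-\varepsilon}$ times in the base-$b$ expansion of $a^n$.*

In particular, $3^n$ has at least $n^{1-\varepsilon}$ non-zero binary digits for almost all $n$. For comparison, Stewart [16] proved a lower bound of order $\log n/\log\log n$ for the number of non-zero digits, valid for all large $n$. A bound of order $\log n$ holds for certain pairs $a,b$ [13]. See [6] for a recent account. I know of no earlier lower bound that is a positive power of $n$, even for infinitely many $n$.

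**Corollary 4.** *Let $x$ be irrational, let $I$ be a non-empty open arc, and let $\varepsilon>0$. Then*
$$\#\{(i,j):0\le i,j<n,\ a^ib^jx\in I\}\ge n^{2-\varepsilon}$$
*for infinitely many $n$. If $x$ is not a Liouville number, this holds for all large $n$.*

This is a counting form of Furstenberg's density theorem [8]. The effective form due to Bourgain, Lindenstrauss, Michel and Venkatesh [5] measures a different quantity, namely how dense an orbit segment is.

We do not prove positive frequency or normality. The threshold $N_0$ is ineffective.

### 1.3 Method

Consider the pairs $(u,j)$ for which $\|a^ub^jx\|$ is small. They form disjoint polygons in the plane. Section 3 shows, using the Subspace Theorem, that the large polygons in a box of side $N$ have total width $O(N)$. Section 4 applies this at every scale and concludes that most columns contain $N^{1-o(1)}$ points outside all the polygons. Section 5 converts such points into visits to a prescribed arc.

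The application of the Subspace Theorem is in the spirit of the gcd bound of Bugeaud, Corvaja and Zannier [7]. Section 5 uses the second-moment method for dilations [1, 3], together with the idea of moving a small difference by an irrational rotation, from [8, 9].

Besides Weyl's equidistribution theorem, the Erdős–Turán inequality and Birkhoff's ergodic theorem, we use only the following result. The $p$-adic absolute value is normalized by $|p|_p=1/p$.

**Subspace Theorem** (Schlickewei [14]; see also [4, Chapter 7]). *Let $d\ge2$, let $P$ be a finite set of primes, and let $\varepsilon>0$. For each $v\in P\cup\{\infty\}$ let $L_{v,1},\dots,L_{v,d}$ be linearly independent linear forms in $d$ variables with rational coefficients. Then the non-zero $\mathbf z\in\mathbb Z^d$ with*
$$\prod_{v\in P\cup\{\infty\}}\ \prod_{i=1}^d|L_{v,i}(\mathbf z)|_v\le(\max_i|z_i|)^{-\varepsilon}$$
*lie in finitely many proper subspaces of $\mathbb Q^d$.*

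## 2. Sites, runs and roofs

Put
$$\delta=\frac1{4b},\qquad K=\lceil\alpha\rceil+3,\qquad \mathcal O=\mathbb Z[1/ab].$$
Let $P$ be the set of primes dividing $ab$, and let $v_p$ be the $p$-adic valuation, with $v_p(0)=+\infty$. For $p\in P$ put
$$\beta_p=v_p(b),\qquad \lambda_p=v_p(a)-\alpha v_p(b).$$
Since $\alpha$ is irrational, every $\lambda_p$ is non-zero. Moreover
$$\lambda_p+\alpha\beta_p\ge0,\qquad \sum_{p\in P}\beta_p\log p=\log b,\qquad \sum_{p\in P}\lambda_p\log p=0 .$$
We may therefore define
$$\kappa=\sum_{\lambda_p>0}\lambda_p\log p=-\sum_{\lambda_p<0}\lambda_p\log p>0.$$

The definitions below refer to an irrational real number $x$. All constants in Sections 2–4 are independent of $x$.

### Roofs

For $r\in\mathcal O$ and $y\in\mathbb R$, define the real number $h_r$ and the set $J_r(y)$ by
$$b^{h_r}|x-r|=\delta,\qquad J_r(y)=\{u\in\mathbb R:\ v_p(r)+\lambda_pu+\beta_py\ge0\text{ for all }p\in P\}.$$
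The set $J_r(y)$ is a closed interval, possibly empty, and it increases with $y$. Since $\lambda_p+\alpha\beta_p\ge0$,
$$u\in J_r(y),\ s\ge0\quad\Longrightarrow\quad [u,u+s/\alpha]\subset J_r(y+s). \tag{2.1}$$
We call $J_r:=J_r(h_r)$ the *roof* of $r$. It is the top edge of the polygon $\{(u,y):u\in J_r(y),\ y\le h_r\}$.

**Lemma 2.1.** *If $r\ne r'$, $s\le t$ and $[s,t]\subset J_r(y)\cap J_{r'}(y)$, then*
$$\kappa(t-s)<\bigl(y-\min(h_r,h_{r'})\bigr)\log b .$$

*Proof.* For $u\in\{s,t\}$ and $p\in P$ we have $\log|r-r'|_p\le(\lambda_pu+\beta_py)\log p$. Take $u=s$ when $\lambda_p>0$ and $u=t$ when $\lambda_p<0$. Summing gives
$$\sum_{p\in P}\log|r-r'|_p\le-\kappa(t-s)+y\log b .$$
Also $|r-r'|<b^{-\min(h_r,h_{r'})}$, because $2\delta<1$. Finally, $|r-r'|\prod_{p\in P}|r-r'|_p\ge1$, because $r-r'$ is a non-zero element of $\mathcal O$. These three inequalities give the lemma. ∎

### Sites and runs

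For an integer $u\ge0$, the *sites of column $u$* are the numbers $y=j+\alpha u$ with $j=0,1,2,\dots$. For such a site, $b^y=a^ub^j$ and $v_p(b^y)=\lambda_pu+\beta_py$. Hence, for $r\in\mathcal O$,
$$b^yr\in\mathbb Z\iff u\in J_r(y).$$
Call the site *active* if $\|b^yx\|>\delta$. Let $A_u$ be the set of active sites of column $u$.

A site $y$ of column $u$ is inactive exactly when some $r\in\mathcal O$ satisfies $u\in J_r(y)$ and $y\le h_r$. This $r$ is unique, since $b^yr$ is the integer nearest to $b^yx$. We call it the *label* of the site.

The sites of a column with a given label are consecutive. Conversely, two consecutive inactive sites have the same label, because $b\delta<1/2$. A *run* is a maximal block of consecutive inactive sites in a column. Thus each run has one label, and each label belongs to at most one run in a column.

Consider a run in column $u$ with label $r$, lowest site $z$ and highest site $z'$. The definitions and (2.1) give
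$$z'\le h_r<z'+1,\qquad [u,\ u+(z'-z)/\alpha]\subset J_r . \tag{2.2}$$
If $z-1$ is a site of column $u$, then $u\in J_r(z)\setminus J_r(z-1)$. In that case there is a prime $p\mid b$ with
$$\Bigl|z+\frac{v_p(r)+\lambda_pu}{\beta_p}\Bigr|\le1 . \tag{2.3}$$

**Lemma 2.2.**

1. *If $y$ is a site of column $u$, $s\ge0$ and $\|b^yx\|>\delta b^{-s}$, then $A_u$ meets $[y,y+s+1]$.*
2. *If $y\in A_u$ and $w\in[0,u]$ is an integer, then $A_{u-w}$ meets $[y-\alpha w,\ y+1]$.*

*Proof.* (1) Otherwise $y,y+1,\dots,y+\lceil s\rceil$ lie in one run, with some label $r$. Then $h_r\ge y+s$, so $\|b^yx\|\le b^y|x-r|\le\delta b^{-s}$, a contradiction.

(2) The number $y-\alpha w$ is a site of column $u-w$, and $\|b^{y-\alpha w}x\|\ge a^{-w}\|b^yx\|>\delta b^{-\alpha w}$. Apply (1). ∎

## 3. The total length of the large roofs

**Proposition 3.1.** *There is a constant $C_1=C_1(a,b)$ such that, for every $M\ge1$, the following holds for all integers $N\ge N_1(a,b,M)$.*

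*Let $x$ be irrational and let $y_0$ be a site of column $u_0$. Let $\sigma_r$ be the length of $J_r\cap[u_0-N,u_0+N]$. Suppose that $\mathcal R\subset\mathcal O$ is finite and that every $r\in\mathcal R$ satisfies*
$$|h_r-y_0|\le2KN,\qquad \sigma_r\ge N/M .$$
*Then $\sum_{r\in\mathcal R}\sigma_r\le C_1N$.*

The essential point is that $C_1$ does not depend on $M$. The next lemma handles possible linear relations among the numbers $r$.

**Lemma 3.2.** *Let $w_1,\dots,w_n$ be non-zero vectors spanning a vector space $G$, and let $s_1<t_1\le s_2<t_2\le\dots\le s_n<t_n$. There are index sets $B^-$ and $B^+$, each indexing a basis of $G$, such that*
$$\sum_{k\in B^+}t_k-\sum_{k\in B^-}s_k\ \ge\ \sum_{k=1}^n(t_k-s_k).$$

*Proof.* Let $B^-$ consist of the $k$ for which $w_k$ is not in the span of the earlier vectors. Let $B^+$ consist of the $k$ for which $w_k$ is not in the span of the later vectors. Both index bases.

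For $u\in\mathbb R$ put
$$G_u^-=\operatorname{span}\{w_k:s_k<u\},\qquad G_u^+=\operatorname{span}\{w_k:t_k>u\}.$$
Then $G_u^-+G_u^+=G$, and therefore
$$\#\{k\in B^+:t_k>u\}-\#\{k\in B^-:s_k\ge u\}=\dim G^+_u+\dim G^-_u-\dim G=\dim(G^+_u\cap G^-_u).$$
The integral of the left side over $\mathbb R$ is $\sum_{B^+}t_k-\sum_{B^-}s_k$. The right side is non-negative. For $u\in(s_k,t_k)$ it is at least $1$, since the intersection contains $w_k$. ∎

*Proof of Proposition 3.1.*

**Step 1: normalization.** Multiplying $x$ and all $r$ by $b^{y_0}$ replaces $h_r$ by $h_r-y_0$ and $J_r$ by $J_r-u_0$. So we may assume $u_0=y_0=0$.

Fix an integer $C_2\ge\max_{p\in P}(|\lambda_p|+2K\beta_p)$ and put $D=(ab)^{C_2N}$. For $|u|\le N$ and $r\in\mathcal R$,
$$|\lambda_pu+\beta_ph_r|\le C_2N\le v_p(D).$$
Since $J_r$ meets $[-N,N]$, it follows that $Dr\in\mathbb Z$. It also follows that adding the same integer multiple of $D$ to $x$ and to all $r\in\mathcal R$ changes neither $h_r$ nor $J_r\cap[-N,N]$. So we may assume $D\le x<2D$. As $|x-r|\le b^{2KN}$ and $C_2\ge2K$, we then have
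$$|r/x-1|\le a^{-2KN},\qquad 0<r\le3D. \tag{3.1}$$

Set
$$C_1=\frac{C_2\log(ab)+2K\log b+2}{\kappa}.$$
We have $C_1>2$, because $C_2\log(ab)\ge\sum_p|\lambda_p|\log p=2\kappa$.

**Step 2: a sequence of counterexamples.** Suppose that, for some $M$, there are counterexamples with $N\to\infty$. Discarding elements, we may assume $|\mathcal R|\le C_1M+1$. Pass to a subsequence along which $\mathcal R=\{r_1,\dots,r_n\}$ has a fixed size. Here $n\ge2$, since each $\sigma_r\le 2N$.

Passing to a further subsequence, we may assume that
$$h_{r_k}/N\to\eta_k\in[-2K,2K],\qquad N^{-1}\bigl(J_{r_k}\cap[-N,N]\bigr)\to[s_k,t_k].$$
Then $t_k-s_k\ge1/M$ and $\sum_k(t_k-s_k)\ge C_1$. If $k\ne l$ and $\eta_k=\eta_l$, then $[s_k,t_k]$ and $[s_l,t_l]$ have disjoint interiors. This follows from Lemma 2.1 with $y=\max(h_{r_k},h_{r_l})$.

Let $U\subset\mathbb Q^n$ be a subspace of least dimension that contains $\mathbf r=(r_1,\dots,r_n)$ for infinitely many terms of the sequence. Keep only those terms. Then
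$$\text{each proper subspace of $U$ contains $\mathbf r$ for only finitely many terms.} \tag{3.2}$$

**Step 3: two bases of $U^*$.** Let $X_1,\dots,X_n$ be the coordinate forms restricted to $U$. They span $U^*$. Suppose that $\sum\gamma_kX_k=0$ with $\gamma_k\in\mathbb Q$. Evaluating at $\mathbf r$, dividing by $x$ and using (3.1), we get $\sum\gamma_k=0$. Consequently
$$\sum_k\gamma_k(x-r_k)=0$$
along the sequence. This has two consequences:

- $X_1$ and $X_2$ are independent, because $r_1\ne r_2$. So $d:=\dim U\ge2$.
- $X_k\notin\operatorname{span}\{X_l:\eta_l>\eta_k\}$, because $|x-r_l|=o(|x-r_k|)$ when $\eta_l>\eta_k$.

For each value $\eta$ taken by the $\eta_k$, consider the quotient
$$G_\eta=\operatorname{span}\{X_l:\eta_l\ge\eta\}\big/\operatorname{span}\{X_l:\eta_l>\eta\}.$$
The images of the $X_k$ with $\eta_k=\eta$ are non-zero and span $G_\eta$. Their intervals $[s_k,t_k]$ have disjoint interiors. Apply Lemma 3.2 to each $G_\eta$, and let $B^-$ and $B^+$ be the unions over $\eta$ of the resulting index sets.

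Both $B^-$ and $B^+$ index bases of $U^*$, and each has $\dim G_\eta$ elements with $\eta_k=\eta$. Hence
$$\sum_{k\in B^-}\eta_k=\sum_{k\in B^+}\eta_k=:\Theta,\qquad \sum_{k\in B^+}t_k-\sum_{k\in B^-}s_k\ge C_1. \tag{3.3}$$

**Step 4: the Subspace Theorem.** Choose $k_0\in B^+$ with $\eta_{k_0}$ maximal. At each place we take a basis of $U^*$:

- at $p\in P$ with $\lambda_p>0$, the forms $X_k$ with $k\in B^-$;
- at $p\in P$ with $\lambda_p<0$, the forms $X_k$ with $k\in B^+$;
- at $\infty$, the form $X_{k_0}$ and the forms $X_k-X_{k_0}$ with $k\in B^+\setminus\{k_0\}$.

Let $\Pi_v$ be the product of the $v$-adic absolute values at $\mathbf r$ of the forms chosen at $v$.

For every $u\in J_{r_k}$ we have $\log|r_k|_p\le(\lambda_pu+\beta_ph_{r_k})\log p$. Take $u$ to be the left endpoint of $J_{r_k}\cap[-N,N]$ if $\lambda_p>0$, and the right endpoint if $\lambda_p<0$. By (3.3),
$$\sum_{p\in P}\log\Pi_p\le N\bigl(-\kappa C_1+\Theta\log b+o(1)\bigr).$$
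At the infinite place, $|r_{k_0}|\le3D$ and $\log|r_k-r_{k_0}|\le-N\eta_k\log b+o(N)$ for $k\in B^+\setminus\{k_0\}$. Since $\eta_{k_0}\le2K$,
$$\log\Pi_\infty\le N\bigl(C_2\log(ab)+(2K-\Theta)\log b+o(1)\bigr).$$
By the choice of $C_1$, we obtain $\prod_v\Pi_v\le e^{-N}$ for large $N$.

Identify $U$ with $\mathbb Q^d$ through the coordinates $X_k$, $k\in B^+$. Then $D\mathbf r$ is a non-zero integer vector with entries at most $3D^2=e^{O(N)}$. Replacing $\mathbf r$ by $D\mathbf r$ does not change $\prod_v\Pi_v$, since $\prod_{v\in P\cup\{\infty\}}|D|_v=1$. The Subspace Theorem therefore places these vectors in finitely many proper subspaces of $U$. This contradicts (3.2). ∎

## 4. Most columns contain many active sites

Call a pair $(u_0,y_0)$ *$N$-admissible* if
$$y_0\in A_{u_0},\qquad u_0\ge N,\qquad y_0-\alpha u_0\ge2KN .$$

**Lemma 4.1 (one scale).** *For every $\tau\in(0,1)$ there is $c>0$ such that, for every sufficiently large integer $M$, there is a positive integer $L_0$ with the following property.*

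*Let $x$ be irrational, let $L\ge L_0$ be an integer, put $N=ML$, and let $(u_0,y_0)$ be $N$-admissible. Put $W=[y_0-KN,y_0+KN]$. Then $A_u\cap W$ is non-empty for each of the $M$ columns*
$$u=u_0-mL,\qquad 0\le m<M .$$
*For all but at most $\tau M$ of these columns, $A_u\cap W$ contains at least $cM$ points at mutual distances at least $5KL$.*

*Proof.* In this proof, "column" means one of these $M$ columns, and implied constants depend only on $a,b$. We take $L_0\ge N_1(a,b,M)$.

By admissibility, every number in $W$ congruent to $\alpha u$ modulo $1$ is a site of column $u$. By Lemma 2.2(2), we can choose in each column a site
$$y_u\in A_u\cap[y_0-\alpha N,\ y_0+1].$$
This proves the first assertion.

**Long runs.** Call a run *long* if it meets $W$ and its highest and lowest sites differ by at least $\alpha L$. The label $r$ of a long run has $h_r\ge y_0-KN$. Call this label *tall* if $h_r>y_0+2KN$.

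If $r$ labels a long run in column $u$, then $u\in J_r(y_0+KN)$. Hence $u_0\in J_r(y_0+2KN)$ by (2.1). Lemma 2.1, with $s=t=u_0$ and $y=y_0+2KN$, now shows that there is at most one tall label.

Let $\mathcal R$ be the set of the remaining labels of long runs, and define $\sigma_r$ as in Proposition 3.1. By (2.2), $\sigma_r\ge L$ for $r\in\mathcal R$. Therefore
$$\sum_{r\in\mathcal R}\sigma_r\le C_1N. \tag{4.1}$$
Also by (2.2), a label $r\in\mathcal R$ occurs in at most $\sigma_r/L+1\le2\sigma_r/L$ columns. If $\sigma_r<N$, each of its runs in these columns has at most $\alpha\sigma_r+1\le(\alpha+1)\sigma_r$ sites.

**Separating the sizes.** Let $\xi\in(0,1)$ be small, to be fixed in terms of $\tau$. Put
$$\theta_0=\xi,\qquad \theta_{i+1}=\theta_i^4,\qquad i_0=\lceil C_1/\xi\rceil .$$
By (4.1), there is $\theta=\theta_i$ with $i<i_0$ such that
$$\sum_{r\in\mathcal R:\ \theta^4N\le\sigma_r<\theta N}\sigma_r\le\xi N .$$
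Call the labels in this sum *medium*. Call $r\in\mathcal R$ *small* if $\sigma_r<\theta^4N$. Call all other labels of long runs *large*, including the tall one if it exists. There are at most $C_1/\theta+1$ large labels.

Put $g=\theta^3$. We require $M\ge\max(\theta_{i_0}^{-3},\alpha+1)$, so that $gN\ge L\ge1$. The intervals
$$Z_u^-=[y_u-gN,\ y_u],\qquad Z_u^+=[y_u,\ y_u+gN]$$
lie in $W$. We discard three kinds of columns.

*(i) Columns containing a long run with a medium label.* There are at most $2\xi N/L=2\xi M$ of these.

*(ii) Columns in which the long runs with small labels contain more than $gN/2$ sites.* Over all columns, these runs contain at most
$$\sum_{r\text{ small}}\frac{2\sigma_r}{L}(\alpha+1)\sigma_r\le2(\alpha+1)C_1\theta^4MN$$
sites. So there are $O(\theta M)$ such columns.

*(iii) Columns in which both $Z_u^-$ and $Z_u^+$ meet long runs with large labels.* Let these labels be $r$ and $r'$ respectively. Since $y_u$ is active, the first run lies below $y_u$ and the second lies above it. Thus $h_r\in Z_u^-$, and the lowest site of the second run lies in $Z_u^+$. By (2.3), some prime $p\mid b$ satisfies
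$$\Bigl|h_r+\frac{v_p(r')+\lambda_pu}{\beta_p}\Bigr|\le3gN .$$
Since $\lambda_p\ne0$, each triple $(r,r',p)$ confines $u$ to an interval of length $O(gN)$. Such an interval contains $O(gM)$ columns. There are $O(\theta^{-2})$ triples, so there are $O(\theta M)$ columns of this kind.

In total we discard $O(\xi M)$ columns. Fix $\xi$ so that this is at most $\tau M$.

**The remaining columns.** In a remaining column, one of $Z_u^\pm$ meets no long run with a large or medium label. That interval contains at least $gN$ sites, and at least $gN/2$ of them lie in no long run.

Each of these $gN/2$ sites is active or has an active site at most $(\alpha+1)L$ above it. That active site is at most $y_0+3N$, so it lies in $W$.

Let $F$ be a maximal subset of $A_u\cap W$ with mutual distances at least $5KL$. Each of the $gN/2$ sites is within $6KL$ of $F$. Hence $|F|(12KL+1)\ge gN/2$, which gives $|F|\ge gM/(26K)$. The lemma follows with $c=\theta_{i_0}^3/(26K)$. ∎

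Since $c$ does not depend on $M$, iterating the lemma loses only an arbitrarily small power.

**Proposition 4.2.** *For every $\varepsilon\in(0,1)$, the following holds for all sufficiently large $N$, uniformly in $x$ and $H$. If $x$ is irrational and $\|(ab)^Nx\|\ge b^{-H}$, then for all but at most $\varepsilon N$ integers $u\in[0,N)$,*
$$\#\{0\le j\le H+(\alpha+2)N:\ \|a^ub^jx\|>\delta\}\ge N^{1-\varepsilon}.$$

*Proof.* Put $\tau=\min(\varepsilon^2/4,\ 1/(5K))$. In Lemma 4.1, fix $M\ge2$ so large that $cM\ge M^{1-\tau}$, and then fix $L_0$. Put $L_k=M^kL_0$ and
$$n_k(u,y)=\#\bigl(A_u\cap[y-2KL_k,\ y+2KL_k]\bigr).$$

We claim that every $L_k$-admissible pair $(u_0,y_0)$ satisfies
$$\frac1{L_k}\sum_{u_0-L_k<u\le u_0}\log n_k(u,y_0)\ \ge\ (1-2\tau)\,k\log M . \tag{4.2}$$
By Lemma 2.2(2), each $n_k(u,y_0)$ in this sum is at least $1$. In particular, (4.2) holds for $k=0$.

Let $k\ge1$ and put $u_m=u_0-mL_{k-1}$ for $0\le m<M$. Lemma 4.1 gives non-empty sets
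$$F_m\subset A_{u_m}\cap[y_0-KL_k,\ y_0+KL_k],$$
each with mutual distances at least $5KL_{k-1}$, such that
$$\frac1M\sum_m\log|F_m|\ge(1-\tau)^2\log M\ge(1-2\tau)\log M. \tag{4.3}$$
For $y\in F_m$, the pair $(u_m,y)$ is $L_{k-1}$-admissible. Indeed, $u_m\ge L_{k-1}$ and $y-\alpha u_m\ge KL_k\ge2KL_{k-1}$.

The intervals of radius $2KL_{k-1}$ about the points of $F_m$ are disjoint and lie within $2KL_k$ of $y_0$. So, for $u_m-L_{k-1}<u\le u_m$, the inequality of arithmetic and geometric means gives
$$\log n_k(u,y_0)\ge\log\sum_{y\in F_m}n_{k-1}(u,y)\ge\log|F_m|+\frac1{|F_m|}\sum_{y\in F_m}\log n_{k-1}(u,y).$$
Average over $u$ and then over $m$. The induction hypothesis and (4.3) give (4.2).

Now let $N$ be large, and take the largest $k$ with $L_k\le\tau N$. Then $\log N-k\log M$ is bounded independently of $N$. Let $u_0\le N$ be a positive multiple of $L_k$. We have
$$\|a^{u_0}b^Nx\|\ge a^{-(N-u_0)}b^{-H}.$$
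By Lemma 2.2(1), there is $y_0\in A_{u_0}$ with
$$N+\alpha u_0\le y_0\le H+(\alpha+1)N+1 .$$
The pair $(u_0,y_0)$ is $L_k$-admissible, since $2KL_k\le2N/5$. Every site $j+\alpha u$ counted by $n_k(u,y_0)$ has $j\le y_0+2KL_k\le H+(\alpha+2)N$.

For large $N$, the right side of (4.2) is at least $(1-3\tau)\log N$. On the other hand, $n_k(u,y_0)\le4KL_k+1\le N$. Apply Markov's inequality to the non-negative function $\log N-\log n_k(u,y_0)$. It shows that $n_k(u,y_0)<N^{1-\varepsilon}$ for at most a proportion $3\tau/\varepsilon$ of the integers $u\in(u_0-L_k,u_0]$.

As $u_0$ varies, these blocks cover all but at most $L_k$ integers of $[0,N)$. The number of exceptions is therefore at most $(3\tau/\varepsilon+\tau)N\le\varepsilon N$. ∎

## 5. From active sites to prescribed arcs

In this section $[R]=\{0,\dots,R-1\}$ and $e(t)=e^{2\pi it}$.

**Proposition 5.1.** *For all $\rho,\eta\in(0,1)$ there are positive integers $R,Q,\ell_0$ with the following property. Suppose that $\|Qz\|\ge\delta$ and that $I_0,\dots,I_{\ell_0-1}$ are open arcs of length $\rho$. Then, for all but at most $\eta R$ integers $i\in[R]$, there is $j\in[\ell_0]$ with $a^ib^jz\in I_j$.*

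Call a subset of $\mathbb T$ *$\rho$-dense* if it meets every open arc of length $\rho$. We use three elementary facts.

**(A)** By the Erdős–Turán inequality, there are $m_0\in\mathbb N$ and $c_0>0$, depending only on $\rho$, such that $z_1,\dots,z_k$ is $\rho$-dense whenever
$$\sum_{m=1}^{m_0}\Bigl|\sum_{l=1}^ke(mz_l)\Bigr|^2<c_0k^2 .$$

**(B)** By Weyl's theorem, $R^{-1}\sum_{i\in[R]}f(\{i\alpha+t\})\to\int_0^1f$ for every $f\in C[0,1]$. The convergence is uniform in $t\in\mathbb R$, and uniform over any bounded equicontinuous family of functions $f$.

**(C)** Let $R\ge4R_1/\eta$, and let $S\subset[R]$ satisfy $|S|\ge\eta R$. Then there are $S'\subset[R_1]$ and $S''\subset[R]$ with
$$S'+S''\subset S,\qquad |S'|\ge\eta R_1/2,\qquad |S''|\ge\eta'R,\quad\text{where }\eta'=2^{-R_1}\eta/4 .$$

To prove (C), note that
$$\sum_{i\in[R]}|(S-i)\cap[R_1]|\ge R_1(|S|-R_1)\ge\tfrac34\eta RR_1 .$$
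So at least $\eta R/4$ of the sets $(S-i)\cap[R_1]$ have size at least $\eta R_1/2$. Let $S'$ be the most frequent of these sets, and let $S''$ be the set of $i$ for which it occurs.

For a non-empty open arc $I$ and a finite set $S$ of non-negative integers, put
$$Y(S,I)=\{z\in\mathbb T:\ a^ib^jz\notin I\text{ for all }i\in S,\ j\ge0\}.$$
This set is closed, and $T_b$ maps it into itself.

**Lemma 5.2.** *Given $I$ and $\eta>0$, there is $R_1$ such that $Y(S,I)$ has upper box dimension at most $1/3$ whenever $S\subset[R_1]$ and $|S|\ge\eta R_1$.*

*Proof.* Take $m_0,c_0$ from (A), with $\rho$ the length of $I$. For a set $F\subset\mathbb R$ of $k$ points at mutual distances at least $1$, put
$$\Phi_F(s)=\sum_{m=1}^{m_0}\Bigl|\sum_{z\in F}e(mb^sz)\Bigr|^2\qquad(0\le s\le1).$$
Integration by parts gives $\int_0^1e(tb^s)\,ds=O(1/|t|)$ for $|t|\ge1$. Expanding the square, we get $\int_0^1\Phi_F=O(m_0k\log 2k)$. Fix $k$ so large that this integral is less than $\eta c_0k^2/2$ for every such $F$. Then fix an integer $\ell$ with $b^{\ell/3}\ge2k$.

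The function $\Phi_F$ depends only on the differences of points of $F$. So the functions $\Phi_F$ with $\operatorname{diam}F\le b^\ell$ form a bounded equicontinuous family. By (B), there is $R_1$ such that all of them satisfy
$$\sum_{i\in[R_1]}\Phi_F(\{i\alpha\})<\eta R_1c_0k^2 .$$
Let $S\subset[R_1]$ with $|S|\ge\eta R_1$. By (A), for each such $F$ there is $i\in S$ for which $b^{\{i\alpha\}}F$ meets $I$ modulo $1$.

Regard $Y=Y(S,I)$ as a subset of $[0,1)$, and let $n\ge\alpha R_1$ be an integer. Suppose that, inside some $b$-adic interval of length $b^{-n}$, the set $Y$ meets $2k$ of the $b$-adic intervals of length $b^{-n-\ell}$. Choose a point of $Y$ from every second one of these. This gives a set $F_0\subset Y$ of $k$ points such that $F=b^{n+\ell}F_0$ has mutual distances in $[1,b^\ell]$. Then for some $i\in S$ the set
$$b^{\{i\alpha\}}F=a^ib^{\,n+\ell-\lfloor i\alpha\rfloor}F_0$$
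meets $I$. The exponent of $b$ is non-negative, so this contradicts the definition of $Y$.

Thus $Y$ meets fewer than $2k$ of these subintervals in every such interval. Its upper box dimension is therefore at most $\log(2k)/(\ell\log b)\le1/3$. ∎

**Lemma 5.3.** *Given $I$ and $\eta>0$, the following holds for all sufficiently large $R$: the set $Y(S,I)$ is finite whenever $S\subset[R]$ and $|S|\ge\eta R$.*

*Proof.* Take $R_1$ from Lemma 5.2 for $\eta/2$, and let $\eta'$ be as in (C). Let $S'\subset[R_1]$ satisfy $|S'|\ge\eta R_1/2$. The closed set $Y(S',I)-Y(S',I)$ has upper box dimension at most $2/3$. Hence
$$\Omega_{S'}=\{s\in[0,1]:\ b^s\bmod1\in Y(S',I)-Y(S',I)\}$$
is closed and has Lebesgue measure zero.

Apply (B) to a continuous majorant of the indicator of $\Omega_{S'}$ with integral less than $\eta'$. There are finitely many sets $S'$. So for all large $R$, all $t\in\mathbb R$ and all these $S'$,
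$$\#\{i\in[R]:\{i\alpha+t\}\in\Omega_{S'}\}<\eta'R. \tag{5.1}$$

Take such an $R$ with $R\ge4R_1/\eta$. Let $S$ be as in the statement, and take $S',S''$ from (C). If $Y(S,I)$ is infinite, it contains points $z,z'$ with $z-z'=b^t\bmod1$ for some $t\le-\alpha R$.

For $i\in S''$ put $j=-\lfloor i\alpha+t\rfloor\ge0$. Both $a^ib^jz$ and $a^ib^jz'$ lie in $Y(S',I)$, and their difference is $b^{\{i\alpha+t\}}$ modulo $1$. So $\{i\alpha+t\}\in\Omega_{S'}$ for every $i\in S''$. This contradicts (5.1). ∎

*Proof of Proposition 5.1.* Take $m_0,c_0$ from (A), and choose $R_1$ with $\eta R_1/2>m_0/c_0$. If $S'\subset[R_1]$ has size $k\ge\eta R_1/2$, then
$$\int_{\mathbb T}\sum_{m=1}^{m_0}\Bigl|\sum_{i\in S'}e(ma^iw)\Bigr|^2dw=m_0k<c_0k^2 .$$
So there is a non-empty open arc $I(S')$ such that $\{a^iw:i\in S'\}$ is $\rho$-dense for every $w\in I(S')$.

Let $\eta'$ be as in (C). By Lemma 5.3, we can fix $R\ge4R_1/\eta$ such that $Y(S'',I(S'))$ is finite for all these $S'$ and all $S''\subset[R]$ with $|S''|\ge\eta'R$. A finite set mapped into itself by $T_b$ consists of rationals. Let $Q$ be a common denominator for the points of these finitely many finite sets.

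The compact set $\{z:\|Qz\|\ge\delta\}$ misses all the sets $Y(S'',I(S'))$. By compactness there is $\ell_0$ such that, for every $z$ in this set and every such pair $S',S''$,
$$a^ib^jz\in I(S')\quad\text{for some }i\in S''\text{ and }j\in[\ell_0]. \tag{5.2}$$

Now let $z$ and $I_0,\dots,I_{\ell_0-1}$ be as in the proposition. Let $S$ be the set of $i\in[R]$ for which the conclusion fails. If $|S|\ge\eta R$, then $S\supset S'+S''$ as in (C). By (5.2), the set $\{a^ib^jz:i\in S\}$ is $\rho$-dense for some $j\in[\ell_0]$. It therefore meets $I_j$, contrary to the definition of $S$. ∎

## 6. Proofs of the main results

### Proof of Theorem 2

Take $R,Q,\ell_0$ from Proposition 5.1 with $\eta=\varepsilon/8$. Apply Proposition 4.2 to $Qx$, with $\varepsilon/(4R)$ in place of $\varepsilon$.

Split the integers of $[0,N)$ into blocks $u_0+[R]$, leaving fewer than $R$ integers over. The blocks whose first element is exceptional in Proposition 4.2 contain at most $\varepsilon N/4$ integers in total. For any other block, the set
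$$\mathcal J=\{0\le j\le H+(\alpha+2)N:\ \|Qa^{u_0}b^jx\|>\delta\}$$
has at least $N^{1-\varepsilon/4}$ elements.

Say that $u$ *succeeds at $j$* if $a^ub^{j'}x\in I_{j'}$ for some $j'\in j+[\ell_0]$. For $j\in\mathcal J$, apply Proposition 5.1 to $z=a^{u_0}b^jx$ and the arcs $I_j,\dots,I_{j+\ell_0-1}$. It shows that all but at most $\eta R$ elements of the block succeed at $j$.

By double counting, all but at most $2\eta R$ elements $u$ of the block succeed at half or more of the $j\in\mathcal J$. Each visit time $j'$ accounts for at most $\ell_0$ values of $j$. So, for large $N$, each such $u$ has at least
$$\frac{|\mathcal J|}{2\ell_0}\ge N^{1-\varepsilon}$$
visit times $j'<H+(\alpha+3)N$. The number of other $u\in[0,N)$ is at most $\varepsilon N/4+2\eta N+R$, which is at most $\varepsilon N$ for large $N$. ∎

### Proof of Theorem 1

The circle has a countable base of arcs, so it suffices to treat one arc $I$, of length $\rho<1$. We use Theorem 2 with $I_j=I-\omega_j$.

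(1) Suppose the conclusion fails on a set of positive measure. Then there are $\gamma\in(0,1)$ and $n_0$ such that
$$E=\{x:\ V_n(x,I)\le n^\gamma\text{ for all }n\ge n_0\}$$
has positive measure. The rationals are $\mu$-null. So by Birkhoff's theorem there is an irrational $x$ whose $T_a$-orbit visits $E$ with some asymptotic frequency $f>0$. Fix $0<\varepsilon<\min(f,1-\gamma)$, and take $Q$ from Theorem 2.

We have $\|abz\|=ab\|z\|$ whenever $\|z\|<1/(2ab)$. Since $Qx$ is irrational, it follows that $\|Q(ab)^Nx\|\ge1/(2ab)$ for infinitely many $N$. Apply Theorem 2 to these $N$ with $H=\log_b(2ab)$.

Since $\varepsilon<f$, for each large such $N$ there is a non-exceptional $u<N$ with $a^ux\in E$. For $n=\lceil H+(\alpha+3)N\rceil$ we obtain
$$N^{1-\varepsilon}\le V_n(a^ux,I)\le n^\gamma .$$
This is impossible for large $N$, because $1-\varepsilon>\gamma$.

(2) Fix $\varepsilon\in(0,1/2)$ and take $Q$ from Theorem 2. Given a large $n$, put
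$$N=\lfloor(n/2)^{1/(1+\varepsilon)}\rfloor,\qquad H=N^{1+\varepsilon}.$$
Then $H+(\alpha+3)N\le n$ and $N^{1-\varepsilon}\ge n^{1-2\varepsilon}$.

If $x$ is irrational and not Liouville, then $\|Q(ab)^Nx\|\ge b^{-H}$ for all large $n$. So the hypothesis of Theorem 2 holds on a set of measure $1-o(1)$. Put $B_n=\{x:V_n(x,I)<n^{1-2\varepsilon}\}$. By the invariance of $\mu$ and Theorem 2,
$$\mu(B_n)=\int\frac1N\sum_{u=0}^{N-1}\mathbf 1_{B_n}(a^ux)\,d\mu(x)\le\varepsilon+o(1).$$
Since $\varepsilon$ is arbitrary, this proves (2). ∎

### Proof of Corollary 3

Let $I$ be the interior of the set of numbers in $[0,1)$ whose base-$b$ expansion begins with the word $1w1$. Fix $0<\varepsilon'<\min(\varepsilon,1)$, and use Theorem 2 with $\varepsilon'$ and $I_j=I$.

For large $N$ put $H=\lceil(\alpha+2)N\rceil$ and $x=b^{-H}+\xi$, where $\xi>0$ is irrational and sufficiently small in terms of $N$. Then $b^{-H}\le Q(ab)^Nx<1/2$, so the theorem applies.

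For $u<N$, the expansion of $a^ub^{-H}$ consists of zeros, then the digits of $a^u$, then zeros. If $\xi$ is small enough, the expansion of $a^ux$ agrees with it in the first $\lceil H+(\alpha+3)N\rceil+|w|+2$ places. Each visit counted by Theorem 2 therefore gives a distinct occurrence of $1w1$ inside the digits of $a^u$.

So for all but at most $\varepsilon'N$ integers $u<N$, the word $w$ occurs in $a^u$ at least $N^{1-\varepsilon'}$ times. The exceptional set in the corollary thus has upper density at most $\varepsilon'$. Let $\varepsilon'\to0$. ∎

### Proof of Corollary 4

Apply Theorem 2 with a small $\varepsilon'>0$ and $I_j=I$, shrinking $I$ if necessary, and sum over $u$. Whenever its hypothesis holds, we get at least $(1-\varepsilon')N^{2-\varepsilon'}$ pairs $(u,j)$ with $a^ub^jx\in I$ and $0\le u,j<H+(\alpha+3)N$.

As in the proof of Theorem 1(1), every irrational $x$ satisfies the hypothesis with $H=\log_b(2ab)$ for infinitely many $N$. This gives the first assertion. If $x$ is not Liouville, the choice of $N$ and $H$ in the proof of Theorem 1(2) works for every large $n$. Taking $\varepsilon'$ small in terms of $\varepsilon$ gives the second assertion. ∎

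## References

1. N. Alon and Y. Peres, *Uniform dilations*, Geom. Funct. Anal. 2 (1992), 1–28.
2. V. Becher, Y. Bugeaud and S. Lew Deveali, *Normal numbers to multiplicatively independent bases in Cantor sets of Hausdorff dimension zero*, arXiv:2612.09007.
3. D. Berend and Y. Peres, *Asymptotically dense dilations of sets on the circle*, J. London Math. Soc. (2) 47 (1993), 1–17.
4. E. Bombieri and W. Gubler, *Heights in Diophantine Geometry*, Cambridge University Press, 2006.
5. J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, *Some effective results for ×a×b*, Ergodic Theory Dynam. Systems 29 (2009), 1705–1722.
6. Y. Bugeaud, *On the binary representation of powers of 3*, arXiv:2608.23017.
7. Y. Bugeaud, P. Corvaja and U. Zannier, *An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$*, Math. Z. 243 (2003), 79–84.
8. H. Furstenberg, *Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation*, Math. Systems Theory 1 (1967), 1–49.
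9. M. Hochman, *Dense ×b-orbits from ×a-invariant sets and measures, in zero entropy*, arXiv:2609.21481.
10. M. Hochman and P. Shmerkin, *Equidistribution from fractal measures*, Invent. Math. 202 (2015), 427–479.
11. B. Host, *Nombres normaux, entropie, translations*, Israel J. Math. 91 (1995), 419–428.
12. E. Lindenstrauss, *p-adic foliation and equidistribution*, Israel J. Math. 122 (2001), 29–42.
13. D. G. Radcliffe, *Elementary bounds on digital sums of powers, factorials, and LCMs*, arXiv:2511.15850.
14. H. P. Schlickewei, *The p-adic Thue–Siegel–Roth–Schmidt theorem*, Arch. Math. (Basel) 29 (1977), 267–270.
15. S. Schmieding, *Invariant random compacts for ×p, ×q on the circle*, arXiv:2611.16008.
16. C. L. Stewart, *On the representation of an integer in two different bases*, J. Reine Angew. Math. 319 (1980), 63–72.
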